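\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage[colorlinks,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Lb}{\bar\Lambda}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Super-roughness in the random-phase sine-Gordon model]{Super-roughness of the ground state of the random-phase sine-Gordon model}
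\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the ground state of the two-dimensional random-phase sine-Gordon model of Cardy and Ostlund in a box of size $L$. We prove that the height variance is at least of order $\log^2L$, which is the lower bound in the super-roughness conjecture at zero temperature. The result holds for Gaussian random fields of arbitrarily small strength, and more generally whenever the field exceeds a fixed constant with positive probability. It follows from two properties of the pinning forces: they are pairwise negatively correlated, and their covariance at distance $r$ has size at least $r^{-4}$.
\end{abstract}

\maketitle

\section{Introduction}
Let $h=(h_x)_{x\in\Z^2}$ be iid random vectors in $\R^2$ with a rotation-invariant law. We write $h_x=\rho_x(\cos a_x,\sin a_x)$, where the phases $a_x$ are iid uniform and independent of the amplitudes $\rho_x\ge0$. Given the box $\Lambda=\{-L,\ldots,L\}^2$, the random-phase sine-Gordon model assigns to a height function $\varphi:\Z^2\to\R$ vanishing outside $\Lambda$ the energy
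\begin{equation}\label{eq:H}
H(\varphi)\,:=\,\frac12\sum_{x\sim y}(\varphi_x-\varphi_y)^2-\sum_{x\in\Lambda}\rho_x\cos(\varphi_x-a_x),
\end{equation}
where the first sum runs over nearest-neighbor edges. It describes an XY model in a random field when vortices are excluded, as well as a pinned planar array of flux lines or the surface of a disordered crystal. Almost surely $H$ has a unique minimizer, the ground state, which we still denote by $\varphi$. It solves
\begin{equation}\label{eq:EL}
-\Delta\varphi=\sigma\quad\text{in $\Lambda$},\qquad\sigma_x:=-\rho_x\sin(\varphi_x-a_x),
\end{equation}
and we call $\sigma_x$ the pinning force at $x$.

Since the work of Cardy and Ostlund~\cite{CO} and of Toner and DiVincenzo~\cite{TD}, this model is expected to be \emph{super-rough} at low and zero temperature: the height variance should grow like $\log^2L$, whereas it grows like $\log L$ for the Gaussian free field. We prove the corresponding lower bound for the ground state. The paper contains two results.
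\begin{enumerate}[(i)]
\item Pinning forces at distinct sites are negatively correlated, for every law of the amplitudes. Consequently, the variance of a linear statistic of $\varphi$ is a sum of nonnegative terms indexed by pairs of sites. We also bound each term from below by a $2\times2$ determinant of second derivatives of the Green function, which gives $-\E[\sigma_x\sigma_y]\ge c|x-y|^{-4}$.
\smallskip\item The ground state is super-rough, in the sense that $\E[\varphi_0^2]\ge c\log^2L$. The constant $c$ is positive as soon as $\Pm[\rho_0\ge40]>0$, and in particular for a Gaussian field of any strength.
\end{enumerate}

\medskip
Let us place these results among earlier work on the super-roughness conjecture. The $\log^2$ law comes from a renormalization group expansion near the glass transition, later refined in~\cite{HF,PRLSW} and continued to low temperature in~\cite{LS}. It was disputed for some time, as variational replica calculations give a single logarithm~\cite{Kor}. At zero temperature it is supported by exact numerical computation of ground states of related solid-on-solid models~\cite{ZMS,RB}. On the mathematical side, the conjecture is discussed by Garban and Sep\'ulveda~\cite[Appendix~B]{GS}, who prove a lower bound of order $\log L$ at high temperature, and by Dario, Harel, and Peled~\cite{DHP}. For ground states, Dembin, Elboim, Hadas, and Peled~\cite{DEHP} obtain the upper bound $\E|\varphi_0|\le CL^{1/2}$ for a class of environments that includes periodic ones, while their lower bounds concern environments that decorrelate in the height direction. We know of no published lower bound of larger order than $\log L$ for the model~\eqref{eq:H}, at any temperature.

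The proof uses no expansion. Each force is the derivative of the ground state energy with respect to one phase. Stokes' theorem then expresses $-\E[\sigma_x\sigma_y]$ through the signed area swept by the spin $(\cos\varphi_x,\sin\varphi_x)$ when the phase $a_y$ makes a full turn. We show that this area is nonnegative, and that it is of order one if three strongly pinned sites around $x$ change wells at three different moments of the turn. The probability of the latter event is estimated by averaging a Jacobian. Three classical ideas enter the argument. The first is the monotonicity of minimizers of submodular functions~\cite{Topkis}, a static form of the no-passing rule for pinned media~\cite{Mid}. The second is the statistical tilt symmetry~\cite{SVBO,HF}, which is also central in~\cite{DEHP}. The third is the fact that the Jacobian determinant is a null Lagrangian~\cite[Section~8.1]{Evans}.

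\medskip
Section~\ref{sec:res} contains the assumptions and the statements, and says which parts of the conjecture remain open. Section~\ref{sec:tools} collects standard facts on submodular minimization, Lipschitz maps, and lattice Green functions. The proofs occupy Section~\ref{sec:proofs}.

\subsection*{Notation}
\begin{enumerate}[$\bullet$]
\item From now on, constants $C\ge1$ and the constants implicit in $\lesssim$, $\gtrsim$, $O(\cdot)$ are universal, unless a subscript indicates otherwise.
\smallskip\item We set $\T:=\R/2\pi\Z$, $\omega(t):=(\cos t,\sin t)$, and $\xi\wedge\xi':=\xi_1\xi_2'-\xi_2\xi'_1$. Thus $h_x=\rho_x\omega(a_x)$, the potential at $x$ in~\eqref{eq:H} is $-h_x\cdot\omega(\varphi_x)$, and $\omega(s)\wedge\omega(t)=\sin(t-s)$. The canonical basis of $\R^2$ is $(e_1,e_2)$.
\smallskip\item We set $\Lambda_r:=\{x\in\Z^2:|x|_\infty\le r\}$, so that $\Lambda=\Lambda_L$. All sites outside $\Lambda$ are merged into one vertex $\partial$, multiple edges being kept, and $\Lb:=\Lambda\cup\{\partial\}$. For $\varphi\in\R^{\Lb}$ we write $\Dc(\varphi):=\frac12\sum_{x\sim y}(\varphi_x-\varphi_y)^2$ and $\Delta\varphi_x:=\sum_{y:y\sim x}(\varphi_y-\varphi_x)$.
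\smallskip\item $G$ is the Green function of $-\Delta$ in $\Lambda$, vanishing at $\partial$, and $Gf:=\sum_{y\in\Lambda}G(\cdot,y)f_y$.
\end{enumerate}

\section{Main results}\label{sec:res}

\subsection{Assumptions}
The vectors $h_x$ are iid with a rotation-invariant law, and no moment condition is imposed. Our lower bounds depend on this law only through
\begin{equation}\label{eq:p}
p\,:=\,\Pm[\rho_0\ge40].
\end{equation}
The main example is the Gaussian field with covariance $\gamma^2\operatorname{Id}$, for which $p=\exp(-800/\gamma^2)$ is positive for every $\gamma>0$. Other examples are constant amplitudes $\rho_x\equiv\rho\ge40$, and such amplitudes placed on a Bernoulli set of arbitrarily low density.

\begin{rem}[Dependent amplitudes]
All arguments are carried out conditionally on the amplitudes. These may thus have any joint law, provided that the phases remain iid uniform and independent of them. One only has to replace $p^4$ below by a lower bound on the probability that four given amplitudes are all at least $40$.
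\end{rem}

\subsection{Correlations of pinning forces}
Define the force at the boundary vertex by $\sigma_\partial:=-\sum_{x\in\Lambda}\sigma_x$, and set
\[J(x,y)\,:=\,-\E[\sigma_x\sigma_y],\qquad x,y\in\Lb,\quad x\ne y.\]
The forces and the heights are centered, see Lemma~\ref{lem:force}, so $-J$ is a covariance. Our first theorem gives its sign and compares it with the $2\times2$ matrix $M(x,y)$ with entries
\begin{equation}\label{eq:M}
M_{ji}(x,y)\,:=\,G(x+e_j,y+e_i)-G(x+e_j,y)-G(x,y+e_i)+G(x,y).
\end{equation}

\begin{theor}\label{th:force}
The following holds for every $L\ge1$.
\begin{enumerate}[(i)]
\item We have $J(x,y)\ge0$ for all distinct $x,y\in\Lb$. Moreover, for all $f:\Lambda\to\R$, setting $v:=Gf$,
\begin{equation}\label{eq:Dirichlet}
\E\bigg[\Big(\sum_{x\in\Lambda}f_x\varphi_x\Big)^2\bigg]\,=\,\frac12\sum_{x,y\in\Lb,\,x\ne y}J(x,y)\,(v_x-v_y)^2.
\end{equation}
\item For all $x,y\in\Lambda_{L-1}$ with $|x-y|\ge3$,
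\begin{equation}\label{eq:Jdet}
J(x,y)\,\gtrsim\,p^4\,|\det M(x,y)|.
\end{equation}
In particular, there is a universal constant $C_0$ such that
\begin{equation}\label{eq:J4}
J(x,y)\,\gtrsim\,p^4|x-y|^{-4}\qquad\text{for $x,y\in\Lambda_{L/2}$ with $C_0\le|x-y|\le L/C_0$.}
\end{equation}
\end{enumerate}
\end{theor}

\subsection{Super-roughness}
The kernel $|x-y|^{-4}$ has a logarithmically divergent second moment in the plane. Through~\eqref{eq:Dirichlet}, this produces one more logarithm than for the Gaussian free field.

\begin{theor}\label{th:rough}
There is a universal constant $C$ such that, for all $L\ge C$,
\begin{equation}\label{eq:one}
\E[\varphi_0^2]\,\gtrsim\,p^4\log^2L,
\end{equation}
and for all $x,y\in\Lambda_{L/4}$ with $|x-y|\ge C$,
\begin{equation}\label{eq:two}
\E[(\varphi_x-\varphi_y)^2]\,\gtrsim\,p^4\log^2|x-y|.
\end{equation}
Furthermore, for all $\chi\in C^\infty_c((-\frac12,\frac12)^2)$, setting $\chi^L_x:=\chi(x/L)$,
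\begin{equation}\label{eq:smooth}
\liminf_{L\uparrow\infty}\frac1{\log L}\,\E\bigg[\Big(\sum_{x\in\Lambda}\varphi_x\,\Delta\chi^L_x\Big)^2\bigg]\,\gtrsim\,p^4\int_{\R^2}|\nabla\chi|^2.
\end{equation}
\end{theor}

For the Gaussian free field, the expectation in~\eqref{eq:smooth} has a finite limit. Super-roughness is therefore visible on macroscopic averages too.

\begin{rem}[What is not proved]
The orders of growth in Theorem~\ref{th:rough} are the predicted ones, but we do not prove matching upper bounds. The prefactor of $\log^2$ is expected to be independent of the law of the amplitudes, which ours is not. The case $p=0$, for instance that of a small constant amplitude, is covered by Theorem~\ref{th:force}(i) only. Finally, positive temperatures are not treated: the spin is then replaced by its thermal average, and our argument for the sign of the swept area no longer applies.
\end{rem}

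\section{Main tools}\label{sec:tools}
The facts gathered here are classical. We state them in the form in which they are used, with brief justifications.

\subsection{Tools from submodular minimization}
We call \emph{admissible} a function
\[U(\varphi)=\Dc(\varphi)+\sum_{z\in\Lb}U_z(\varphi_z),\qquad\varphi\in\R^{\Lb},\]
where each $U_z:\R\to\R\cup\{+\infty\}$ is lower semicontinuous, provided that $U\not\equiv+\infty$ and that the sublevel sets of $U$ are compact. The value $+\infty$ encodes constraints on single heights. Configurations are ordered pointwise.

\begin{lem}[Monotonicity of minimizers; \cite{Topkis}]\label{lem:Topkis}
An admissible function has a least minimizer. If $U,\tilde U$ are admissible and
\begin{equation}\label{eq:Topkis}
U_z(s)+\tilde U_z(t)\,\le\,U_z(t)+\tilde U_z(s)\qquad\text{for all $z\in\Lb$ and $s\le t$},
\end{equation}
then the least minimizer of $U$ lies below the least minimizer of $\tilde U$.
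\end{lem}

Indeed, \eqref{eq:Topkis} and the convexity of the square give
\[U(\min\{\varphi,\psi\})+\tilde U(\max\{\varphi,\psi\})\,\le\,U(\varphi)+\tilde U(\psi).\]
Hence $\min\{\varphi,\psi\}$ minimizes $U$ whenever $\varphi$ minimizes $U$ and $\psi$ minimizes $\tilde U$. For $\tilde U=U$, this shows that the compact set of minimizers is stable under pointwise minima, so it has a least element. The comparison follows from the same observation.

\subsection{Tools from the calculus of Lipschitz maps}
Lipschitz functions are differentiable almost everywhere, and their gradient vanishes almost everywhere on each level set~\cite[Section~3.1]{EG}. By mollification, Green's formula extends to Lipschitz functions $u,v$ on the closed disk of radius $r$:
\begin{equation}\label{eq:Green}
\int_{|k|<r}\nabla u\wedge\nabla v\,dk\,=\,\int_\T u(r\omega(a))\,\frac{d}{da}\big[v(r\omega(a))\big]\,da.
\end{equation}
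We need the following consequence.

\begin{lem}[Mean Jacobian]\label{lem:Jac}
Let $M$ be a $2\times2$ matrix, let $P:\R^2\to\R^2$ be bounded and Lipschitz, and set $T(\lambda):=P(\lambda)-M\lambda$. Then
\[\lim_{r\uparrow\infty}\frac1{\pi r^2}\int_{|\lambda|<r}\det\nabla T\,d\lambda\,=\,\det M.\]
\end{lem}

To see this, write $\det\nabla T-\det M=\nabla P_1\wedge\nabla T_2+\nabla P_2\wedge\nabla(M\lambda)_1$. By~\eqref{eq:Green}, the integral of each term over the disk grows at most linearly in $r$.

\subsection{Tools from discrete potential theory}
Let $g$ be the potential kernel of $\Z^2$, normalized by $\Delta g=\delta_0$.

\begin{lem}[Green function; \cite{FU,LL}]\label{lem:G}
There are a constant $\kappa$ and a smooth function $g_2$ on $\R^2\setminus\{0\}$, homogeneous of degree $-2$, such that
\begin{equation}\label{eq:g}
g(w)\,=\,\tfrac1{2\pi}\log|w|+\kappa+g_2(w)+O(|w|^{-3}).
\end{equation}
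Moreover $G(x,y)=-g(x-y)+\Gamma(x,y)$, where for $L\ge C$ and $x,y\in\Lambda_{L/2}$ the discrete gradients of $\Gamma$ satisfy
\begin{equation}\label{eq:Gamma}
|\nabla_x\Gamma(x,y)|\lesssim L^{-1},\qquad|\nabla_x\nabla_y\Gamma(x,y)|\lesssim L^{-2}.
\end{equation}
\end{lem}

The expansion~\eqref{eq:g} is proved in~\cite{FU}. The function $\Gamma$ is symmetric, and $\Gamma(\cdot,y)$ is harmonic in $\Lambda$ with boundary values $g(\cdot-y)$. So $|\nabla_y\Gamma(\cdot,y)|\lesssim L^{-1}$ on all of $\Lambda$ by the maximum principle. Then~\eqref{eq:Gamma} follows by symmetry and by the gradient estimate for discrete harmonic functions~\cite[Section~6.3]{LL}.

\section{Proof of main results}\label{sec:proofs}
We first relate force correlations to areas. The two parts of Theorem~\ref{th:force} are then proved in Sections~\ref{sec:sign} and~\ref{sec:lower}, and Theorem~\ref{th:rough} in Section~\ref{sec:rough}.

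We regard $H=\Dc-\sum_{x\in\Lambda}h_x\cdot\omega(\varphi_x)$ as a function on $\R^{\Lb}$. It is unchanged when $2\pi$ is added to all heights. Hence its minimizers on
\[\Xc\,:=\,\{\varphi\in\R^{\Lb}:\varphi_\partial\in2\pi\Z\}\]
are the ground states and their translates by multiples of $2\pi$. We set $F:=-\min_\Xc H$.

\subsection{Preliminary estimates}
The first lemma describes a single site. It shows that a large amplitude confines the height to the wells of the potential.

\begin{lem}\label{lem:site}
Let $m,a\in\R$ and $\rho\ge0$, and let $t$ minimize $2(t-m)^2-\rho\cos(t-a)$ over $\R$. Then $|t-m|\le\pi$. If $\rho\ge4\pi^2$, then also $\operatorname{dist}(t,a+2\pi\Z)\le\frac\pi3$.
\end{lem}

\begin{proof}
Comparing $t$ with $t\pm2\pi$ gives the first bound. Comparing $t$ with a point of $a+2\pi\Z$ within distance $\pi$ of $m$ gives $\rho(1-\cos(t-a))\le2\pi^2$, so $\cos(t-a)\ge\frac12$ if $\rho\ge4\pi^2$.
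\end{proof}

Next we identify the forces with derivatives of the energy.

\begin{lem}\label{lem:force}
Fix the amplitudes. Every ground state satisfies $|\Delta\varphi_x|\le4\pi$ for all $x\in\Lambda$. For almost every $a\in\T^\Lambda$, the ground state is unique and
\begin{equation}\label{eq:HF}
\sigma_x\,=\,-\frac{\partial F}{\partial a_x},\qquad x\in\Lambda.
\end{equation}
In particular $\sigma$ and $\varphi=G\sigma$ are centered.
\end{lem}

\begin{proof}
The bound is Lemma~\ref{lem:site}, with $m$ the average of $\varphi$ over the four neighbors of $x$. The function $F$ is a supremum of functions that are $1$-Lipschitz in each $h_x$, so it is Lipschitz in $h$ and in $a$. Suppose that it is differentiable at $a$, and let $\varphi$ be any ground state for these phases. With $\varphi$ frozen, $F+H(\varphi)$ is a nonnegative function of the phases that vanishes at $a$. Its gradient there is zero, so $\partial F/\partial a_x=\rho_x\sin(\varphi_x-a_x)$. By~\eqref{eq:EL}, this determines $\Delta\varphi$ and thus $\varphi$. Finally, derivatives of a periodic Lipschitz function have mean zero.
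\end{proof}

For a map $Z:\T\to\R^2$ of bounded variation, we define the signed area
\[A(Z)\,:=\,\frac12\int_\T\bar Z\wedge dZ,\qquad\bar Z(b):=\tfrac12\big(Z(b-)+Z(b+)\big).\]
A jump at $b$ contributes $\frac12Z(b-)\wedge Z(b+)$, as if it were filled by a straight segment. The next lemma is the link between correlations and areas.

\begin{lem}[Area formula]\label{lem:Stokes}
Let $\rho\ge0$ and let $f(k,b)$ be a Lipschitz function on $\{k\in\R^2:|k|\le\rho\}\times\T$. Assume that for almost every $k$ the map $b\mapsto\nabla_kf(k,b)$ agrees almost everywhere with a map $Z_k$ whose total variation is bounded uniformly in $k$. Then $\hat f(a,b):=f(\rho\,\omega(a),b)$ satisfies
\begin{equation}\label{eq:Stokes}
-\iint_{\T^2}\partial_a\hat f\,\partial_b\hat f\,da\,db\,=\,2\int_{|k|<\rho}A(Z_k)\,dk.
\end{equation}
\end{lem}

\begin{proof}
Let $\eta_\e$ be an even, nonnegative, smooth mollifier, and let a superscript $\e$ denote convolution with $\eta_\e$ in the variable $b$. For fixed $b$, both $u=\partial_bf^\e$ and $v=f^\e$ are Lipschitz in $k$. For almost every $(k,b)$ their gradients are $\partial_bZ_k^\e(b)$ and $Z_k^\e(b)$. Applying~\eqref{eq:Green} and integrating in $b$, we get
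\[-\iint_{\T^2}\partial_a\hat f^\e\,\partial_b\hat f^\e\,da\,db\,=\,\int_{|k|<\rho}\Big(\int_\T Z_k^\e\wedge\partial_bZ_k^\e\,db\Big)dk.\]
As $\hat f$ is Lipschitz, the left-hand side converges to that of~\eqref{eq:Stokes} when $\e\downarrow0$. The inner integral on the right equals $\int_\T(Z_k*\eta_\e*\eta_\e)\wedge dZ_k$, which is bounded uniformly in $k$ and $\e$. Since $\eta_\e*\eta_\e$ is even, $Z_k*\eta_\e*\eta_\e$ tends to $\bar Z_k$ at every point. We conclude by dominated convergence.
\end{proof}

The curves that we meet move counterclockwise on the unit circle, possibly with jumps. Their area is at least that of any inscribed triangle.

\begin{lem}[Monotone curves]\label{lem:circle}\
\begin{enumerate}[(i)]
\item If $\theta_1,\ldots,\theta_m\ge0$ have sum $2\pi$, then $\sum_i\sin\theta_i\ge0$.
\item Let $\Theta:\R\to\R$ be nondecreasing with $\Theta(b+2\pi)=\Theta(b)+2\pi$. Then $\omega\circ\Theta$ has total variation at most $2\pi$ on $\T$. If $b_0<b_1<b_2<b_3=b_0+2\pi$ are continuity points of $\Theta$ and $\theta_i:=\Theta(b_i)-\Theta(b_{i-1})$, then
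\[A(\omega\circ\Theta)\,\ge\,2\sin\tfrac{\theta_1}2\,\sin\tfrac{\theta_2}2\,\sin\tfrac{\theta_3}2\,\ge\,0.\]
\end{enumerate}
\end{lem}

\begin{proof}
The function $\ell(t):=t-\sin t$ is nondecreasing. For $s,t\ge0$ with $s+t\le2\pi$,
\begin{equation}\label{eq:trig}
\ell(s+t)-\ell(s)-\ell(t)\,=\,\sin s+\sin t-\sin(s+t)\,=\,4\sin\tfrac s2\,\sin\tfrac t2\,\sin\tfrac{s+t}2\,\ge\,0.
\end{equation}
So $\ell$ is superadditive on $[0,2\pi]$. This gives $\sum_i\ell(\theta_i)\le\ell(2\pi)=2\pi$, which is~(i).

In~(ii), the bound on the variation holds because $\omega$ is $1$-Lipschitz. Since $\omega\wedge\omega'=1$, the chain rule shows that the atomless part of $d\Theta$ contributes its total mass to $2A(\omega\circ\Theta)$. A jump of size $j$ contributes $\sin j$. Summing over the jumps in one period, and using that $\ell$ is superadditive and nondecreasing,
\[2A(\omega\circ\Theta)\,=\,2\pi-\sum_{\text{jumps }j}\ell(j)\,\ge\,2\pi-\sum_{i=1}^3\ell(\theta_i)\,=\,\sum_{i=1}^3\sin\theta_i.\]
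It remains to apply~\eqref{eq:trig} with $s=\theta_1$ and $t=\theta_2$, noting that $s+t=2\pi-\theta_3$.
\end{proof}

\subsection{Sign of force correlations}\label{sec:sign}
We prove negative correlation conditionally on the amplitudes. When $\rho_y$ is small, the height at $y$ moves both up and down as $a_y$ turns, so Lemma~\ref{lem:circle}(ii) does not apply directly. Instead we decompose the curve traced by the spin at $x$ into counterclockwise polygons.

\begin{lem}[Negative correlation]\label{lem:sign}
For every choice of the amplitudes $\rho=(\rho_z)_{z\in\Lambda}$ and all distinct $x,y\in\Lb$, we have $\E[\sigma_x\sigma_y\,|\,\rho]\le0$.
\end{lem}

\begin{proof}
By symmetry we may take $x\in\Lambda$. We treat $h_x=k\in\R^2$ as a variable. The functions $f(k,b)$ below are suprema of affine functions of $k$, indexed by configurations $\varphi$, with slopes $\omega(\varphi_x)$. Wherever $f(\cdot,b)$ is differentiable, we therefore have
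\begin{equation}\label{eq:slope}
\nabla_kf(k,b)=\omega(\varphi_x)\qquad\text{for every optimal configuration $\varphi$.}
\end{equation}
By Fubini's theorem, for almost every $k$ this holds for almost every $b$. Step~1 deals with $y=\partial$, and Steps~2 to~4 with $y\in\Lambda$.

\step1 The boundary vertex.\\
Fix $h_z$ for $z\ne x$, and set $f(k,b):=-\min\{H(\varphi):\varphi_\partial=b\}$. By Lemma~\ref{lem:Topkis}, the least minimizer is nondecreasing in $b$. It increases by $2\pi$ when $b$ does. By~\eqref{eq:slope} and Lemmas~\ref{lem:Stokes} and~\ref{lem:circle}(ii), applied on the disk of radius $\rho_x$, we get $\iint\partial_a\hat f\,\partial_b\hat f\le0$.

Subtracting $b$ from all heights shows that $\hat f(a_x,b)$ is the value of $F$ at the phases $(a_z-b)_{z\in\Lambda}$. By~\eqref{eq:HF}, its two derivatives are almost everywhere $-\sigma_x$ and $\sum_{z\in\Lambda}\sigma_z=-\sigma_\partial$, evaluated at these shifted phases. Averaging over the remaining phases gives $\E[\sigma_x\sigma_\partial\,|\,\rho]\le0$.

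\step2 Discretization of the height at $y$.\\
Let $y\in\Lambda$ and fix $h_z$ for $z\ne x,y$. For $s\in\R$, minimize $H$ over $\{\varphi\in\Xc:\varphi_y=s\}$, with $h_x=k$ and $h_y=0$. Denote the minimum by $-c_s(k)$ and the least minimizer by $\Psi(s;k)$. Lemma~\ref{lem:Topkis} and periodicity give
\begin{equation}\label{eq:Psi}
\Psi(s;k)\le\Psi(t;k)\quad\text{for $s\le t$},\qquad\Psi(s+2\pi;k)=\Psi(s;k)+2\pi.
\end{equation}
The function $c_s(k)$ is $1$-Lipschitz in $k$. It is $2\pi$-periodic in $s$, and continuous in $s$ because $c_s(k)+2s^2$ is finite and convex. For $h_x=k$ and $a_y=b$ we have
\[F\,=\,\max_{s\in\R}\big(c_s(k)+\rho_y\,\omega(b)\cdot\omega(s)\big).\]
Given $N\ge3$ and $r>0$, we set $S_N:=\{2\pi j/N:0\le j<N\}$ and
\[f_{N,r}(k,b)\,:=\,\max_{s\in S_N}\big(c_s(k)+r\,\omega(b)\cdot\omega(s)\big).\]
For fixed $k$, two of the sinusoids in this maximum agree at no more than two points of $\T$. So the maximizer $s(b)$ is unique and locally constant outside a set of at most $N^2$ points. By~\eqref{eq:slope}, Lemma~\ref{lem:Stokes} applies to $f_{N,r}$ with the step functions
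\[Z_k(b)=\zeta_{s(b)},\qquad\text{where}\quad\zeta_s:=\omega(\Psi_x(s;k)).\]

\step3 For fixed $k$ and $N$, we have $A(Z_k)\ge0$ for all but finitely many $r$.\\
Consider the convex cells
\[Q_s\,:=\,\big\{\xi\in\R^2:c_s(k)+\xi\cdot\omega(s)\ge c_t(k)+\xi\cdot\omega(t)\text{ for all $t\in S_N$}\big\},\qquad s\in S_N.\]
They form a finite polygonal decomposition of the plane, and $r\omega(b)\in Q_{s(b)}$. Give an oriented edge of this decomposition the weight $\zeta_s\wedge\zeta_t$, where $Q_s$ is the cell on its right and $Q_t$ the cell on its left. Reversing the orientation changes the sign of the weight.

Exclude the finitely many $r$ for which the circle $\{|\xi|=r\}$ contains a vertex or is tangent to an edge. When the circle is run counterclockwise and passes from $Q_s$ to $Q_t$, the corresponding jump of $Z_k$ contributes $\zeta_s\wedge\zeta_t$ to $2A(Z_k)$. This is the weight of the crossed edge, oriented out of the disk. Each piece of an edge inside the disk has two ends, which are vertices or crossing points, and its two orientations have opposite weights. Hence
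\begin{equation}\label{eq:flux}
2A(Z_k)\,=\,\sum_{\text{vertices $\xi$ with $|\xi|<r$}}\ \ \sum_{\text{edges $e$ oriented away from $\xi$}}\operatorname{weight}(e).
\end{equation}

Fix a vertex $\xi$, and let $s_1<\ldots<s_m$ be the labels of the cells that contain it. Near $\xi$, the cell $Q_{s_i}$ coincides with the sector
\[\xi+\{\xi':\xi'\cdot\omega(s_i)\ge\xi'\cdot\omega(s_j)\text{ for all $j$}\},\]
which contains the direction $\omega(s_i)$ in its interior. The cells thus appear counterclockwise around $\xi$ in the order $Q_{s_1},\ldots,Q_{s_m}$. With $s_{m+1}:=s_1+2\pi$, the inner sum in~\eqref{eq:flux} equals
\[\sum_{i=1}^m\zeta_{s_i}\wedge\zeta_{s_{i+1}}\,=\,\sum_{i=1}^m\sin\big(\Psi_x(s_{i+1};k)-\Psi_x(s_i;k)\big).\]
By~\eqref{eq:Psi} these increments are nonnegative and have sum $2\pi$. The sum of their sines is nonnegative by Lemma~\ref{lem:circle}(i).

\step4 Passage to the limit.\\
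By Step~3 and Fubini's theorem, for almost every $r$ we have $A(Z_k)\ge0$ for almost every $k$. We may thus choose $r_N\to\rho_y$ such that, by Lemma~\ref{lem:Stokes}, the functions $\hat f_N(a,b):=f_{N,r_N}(\rho_x\omega(a),b)$ satisfy
\[\iint_{\T^2}\partial_a\hat f_N\,\partial_b\hat f_N\,da\,db\,\le\,0.\]
They converge uniformly to $F$, viewed as a function of $(a_x,a_y)=(a,b)$, and they are uniformly Lipschitz. Being suprema of sums of sinusoids with bounded amplitudes, they all become convex after adding the same multiple of $a^2+b^2$. Their gradients therefore converge almost everywhere to that of $F$, and the inequality passes to the limit. By~\eqref{eq:HF}, averaging over the remaining phases gives $\E[\sigma_x\sigma_y\,|\,\rho]\le0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:force}(i)]
The forces are bounded by Lemma~\ref{lem:force}, so we may average Lemma~\ref{lem:sign} over the amplitudes and obtain $J\ge0$. Since $\varphi=G\sigma$ and $v_\partial=0$, we have $\sum_{x\in\Lambda}f_x\varphi_x=\sum_{x\in\Lb}v_x\sigma_x$. As $\sum_{x\in\Lb}\sigma_x=0$,
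\[\Big(\sum_{x\in\Lb}v_x\sigma_x\Big)^2\,=\,-\frac12\sum_{x,y\in\Lb}\sigma_x\sigma_y\,(v_x-v_y)^2.\]
Taking expectations gives~\eqref{eq:Dirichlet}.
\end{proof}

\subsection{Lower bound on force correlations}\label{sec:lower}
Fix $x,y\in\Lambda_{L-1}$ with $|x-y|\ge3$, and set $x_0:=x$, $x_1:=x+e_1$, $x_2:=x+e_2$. In the three lemmas of this section the amplitudes are fixed, with
\[\rho_y\ge4\pi^2.\]
We write $b\in\R$ for the phase at $y$, and $a\in\R^{\Lambda\setminus\{y\}}$ for real representatives of the other phases. For $\lambda\in\R^2$, we add a dipole at $y$ to the energy:
\[H_{b,\lambda}(\varphi)\,:=\,H(\varphi)|_{a_y=b}-\sum_{i=1}^2\lambda_i(\varphi_{y+e_i}-\varphi_y).\]
This function attains its minimum on $\Xc$, and it is again unchanged when $2\pi$ is added to all heights. The linear term only shifts the parameter $m$ in Lemma~\ref{lem:site}. So every minimizer has a translate that satisfies $|\varphi_y-b|\le\frac\pi3$. Let $\Phi(b,\lambda)=\Phi(b,\lambda;a)$ be the least minimizer of $H_{b,\lambda}$ under this constraint. It is a minimizer on all of $\Xc$, and
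\begin{equation}\label{eq:per}
\Phi(b+2\pi,\lambda)=\Phi(b,\lambda)+2\pi.
\end{equation}

The response to a dipole has no sign. The next lemma shows that it is dominated by a comparable rotation of the phase at $y$.

\begin{lem}[Monotonicity in a cone]\label{lem:cone}
If $b'-b\ge2|\lambda'-\lambda|_\infty$, then $\Phi(b,\lambda)\le\Phi(b',\lambda')$.
\end{lem}

\begin{proof}
Set $\theta:=\frac12(b'-b)$ and $\mu:=\lambda'-\lambda$, so that $|\mu_i|\le\theta$. Let $W:=-\rho_y\cos$ on $[-\frac\pi3,\frac\pi3]$ and $W:=+\infty$ elsewhere. On this interval $W''\ge\frac12\rho_y$. Let $U(\psi):=H_{b,\lambda}(\psi)$ and $\tilde U(\psi):=H_{b',\lambda'}(\psi+\theta\delta_y)$, both including their constraints at $y$ and $\partial$. Since
\[\Dc(\psi+\theta\delta_y)=\Dc(\psi)+4\theta\psi_y-\theta\sum_{z:z\sim y}\psi_z+2\theta^2,\]
both functions are admissible. We check~\eqref{eq:Topkis}, ignoring additive constants.

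For $z\ne y$, the function $\tilde U_z$ is the sum of $U_z$ and a linear function. Its slope is $-\theta-\mu_i\le0$ if $z=y+e_i$, a negative multiple of $\theta$ if $z$ is another neighbor of $y$, and zero otherwise. So~\eqref{eq:Topkis} holds at these sites. At $y$ we have
\[U_y(t)=W(t-b)+(\lambda_1+\lambda_2)t,\qquad\tilde U_y(t)=W(t-b-\theta)+(\lambda_1'+\lambda_2'+4\theta)t.\]
Let $s\le t$. If $U_y(t)+\tilde U_y(s)$ is finite, then $b+\theta-\frac\pi3\le s\le t\le b+\frac\pi3$. Both functions are then finite on $[s,t]$, and on this interval
\[(\tilde U_y-U_y)'\,\le\,-\tfrac12\rho_y\theta+\mu_1+\mu_2+4\theta\,\le\,(6-2\pi^2)\theta\,\le\,0.\]
Thus~\eqref{eq:Topkis} also holds at $y$, and Lemma~\ref{lem:Topkis} yields $\Phi(b,\lambda)\le\Phi(b',\lambda')-\theta\delta_y$.
\end{proof}

For $z\in\{x_0,x_1,x_2\}$, define the \emph{flip time}
\[\tau_z(\lambda;a)\,:=\,\inf\{b\in\R:\Phi_z(b,\lambda;a)>a_z+\pi\}.\]
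By~\eqref{eq:per} and Lemma~\ref{lem:cone}, it is finite and satisfies
\begin{equation}\label{eq:Lip}
|\tau_z(\lambda';a)-\tau_z(\lambda;a)|\,\le\,2|\lambda'-\lambda|_\infty.
\end{equation}
It is measurable in $a$, because the least minimizer is lower semicontinuous in $a$ and the infimum may be taken over rational $b$. By~\eqref{eq:per}, the function
\[q_z(a)\,:=\,\tau_z(0;a)-a_z\]
is $2\pi$-periodic in each phase. Hence
\[\Ec\,:=\,\big\{a:\text{$\tau_{x_0}(0;a)$, $\tau_{x_1}(0;a)$, $\tau_{x_2}(0;a)$ are pairwise distinct modulo $2\pi$}\big\}\]
is a measurable subset of $\T^{\Lambda\setminus\{y\}}$. The following estimate is the source of the exponent $4$ in~\eqref{eq:J4}.

\begin{lem}[Three distinct flip times]\label{lem:three}
For iid uniform phases, $\Pm[\Ec]\ge\frac1{32}|\det M(x,y)|$.
\end{lem}

\begin{proof}
We study the map $T(\cdot\,;a):\R^2\to\R^2$ with components $T_j:=\tau_{x_j}-\tau_{x_0}$, $j=1,2$.

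\step1 Behavior of $T$ at infinity.\\
Let
\[u^\lambda\,:=\,\sum_{i=1}^2\lambda_i\big(G(\cdot,y+e_i)-G(\cdot,y)\big).\]
Then $u^\lambda_\partial=0$ and $-\Delta u^\lambda=\sum_i\lambda_i(\delta_{y+e_i}-\delta_y)$ in $\Lambda$. This equation also holds at $\partial$, since both sides have sum zero over $\Lb$. Completing the square, we get for all $\varphi\in\Xc$,
\[\Dc(\varphi)-\sum_{i=1}^2\lambda_i(\varphi_{y+e_i}-\varphi_y)\,=\,\Dc(\varphi-u^\lambda)-\Dc(u^\lambda).\]
The dipole is thus removed by subtracting $u^\lambda$ from all heights and all phases, which is the statistical tilt symmetry. It follows that
\[\Phi(b,\lambda;a)=u^\lambda+\Phi(b-u^\lambda_y,0;a-u^\lambda),\qquad\tau_z(\lambda;a)=u_y^\lambda+\tau_z(0;a-u^\lambda).\]
By~\eqref{eq:M} we have $u^\lambda_{x_j}-u^\lambda_{x_0}=(M\lambda)_j$ with $M:=M(x,y)$. Therefore
\begin{equation}\label{eq:T}
T_j(\lambda;a)\,=\,T_j(0;a-u^\lambda)\,=\,a_{x_j}-a_{x_0}+(q_{x_j}-q_{x_0})(a-u^\lambda)-(M\lambda)_j.
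\end{equation}

The configuration $\Phi(b,0;a)$ is a translate of a ground state. By Lemma~\ref{lem:force}, its oscillation is bounded by a constant depending only on $L$. As $|\Phi_y(b,0;a)-b|\le\frac\pi3$, we get $|\Phi_z(b,0;a)-b|\le C_L$, so the functions $q_z$ are bounded. In view of~\eqref{eq:Lip} and~\eqref{eq:T}, Lemma~\ref{lem:Jac} gives for every $a$,
\begin{equation}\label{eq:meanJac}
\lim_{r\uparrow\infty}\frac1{\pi r^2}\int_{|\lambda|<r}\det\nabla_\lambda T(\lambda;a)\,d\lambda\,=\,\det M.
\end{equation}

\step2 Support of the Jacobian.\\
By~\eqref{eq:Lip}, the entries of $\nabla_\lambda T$ are bounded by $4$, so $|\det\nabla_\lambda T|\le32$. If $a-u^\lambda\notin\Ec$, then by the first identity in~\eqref{eq:T} one of $T_1$, $T_2$, $T_1-T_2$ takes a value in $2\pi\Z$ at $\lambda$. On each of these countably many level sets, the gradient of the corresponding function vanishes almost everywhere, and so does $\det\nabla_\lambda T$. Hence, for almost every $\lambda$,
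\[|\det\nabla_\lambda T(\lambda;a)|\,\le\,32\cdot\mathbf 1_\Ec(a-u^\lambda).\]
Combined with~\eqref{eq:meanJac}, this gives
\[|\det M|\,\le\,32\,\liminf_{r\uparrow\infty}\frac1{\pi r^2}\int_{|\lambda|<r}\mathbf 1_\Ec(a-u^\lambda)\,d\lambda.\]
For each $\lambda$, the phases $a-u^\lambda$ are iid uniform modulo $2\pi$. We take expectations and conclude by Fatou's lemma.
\end{proof}

When the three sites are strongly pinned, distinct flip times force the spin at $x$ to sweep an area of order one.

\begin{lem}[Swept area]\label{lem:swept}
Assume that $\rho_{x_1},\rho_{x_2}\ge4\pi^2$ and $4\pi^2\le\rho_x\le40$. Then, for all $a\in\Ec$,
\[A\big(\omega\circ\Phi_x(\cdot\,,0;a)\big)\,\ge\,2\sin^3(\tfrac\pi{66}).\]
\end{lem}

\begin{proof}
We omit $\lambda=0$ and $a$ from the notation. For $z\in\{x_0,x_1,x_2\}$, Lemma~\ref{lem:site} provides integers $n_z(b)$ such that $|\Phi_z(b)-a_z-2\pi n_z(b)|\le\frac\pi3$. The function $n_z$ is nondecreasing and satisfies $n_z(b+2\pi)=n_z(b)+1$. Also, $n_z(b)\ge1$ if and only if $\Phi_z(b)>a_z+\pi$. So $n_z$ increases by one across each point of $\tau_z+2\pi\Z$. Consequently, $\Phi_z$ increases by at least $\frac{4\pi}3$ over any interval that contains such a point in its interior.

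Since $a\in\Ec$, there are continuity points $b_0<b_1<b_2<b_3=b_0+2\pi$ of $\Phi_x$ such that each open interval $(b_{i-1},b_i)$ contains, modulo $2\pi$, the flip time of one of the three sites. Let $\theta_i:=\Phi_x(b_i)-\Phi_x(b_{i-1})$. If that site is $x$, then $\theta_i\ge\frac{4\pi}3$. Otherwise we use the Euler--Lagrange equation at $x$,
\[4\Phi_x(b)+\rho_x\sin(\Phi_x(b)-a_x)\,=\,\sum_{z:z\sim x}\Phi_z(b).\]
Between $b_{i-1}$ and $b_i$, all terms on the right are nondecreasing and one of them increases by at least $\frac{4\pi}3$. The left-hand side increases by at most $(4+\rho_x)\theta_i\le44\,\theta_i$. So $\theta_i\ge\frac\pi{33}$ in all cases. As $\theta_1+\theta_2+\theta_3=2\pi$, we get $\sin\frac{\theta_i}2\ge\sin\frac\pi{66}$ for each $i$, and Lemma~\ref{lem:circle}(ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:force}(ii)]
Fix amplitudes such that $\rho_{x_0},\rho_{x_1},\rho_{x_2},\rho_y\ge40$, and note that $40>4\pi^2$. Fix also the phases at all sites other than $x,y$, and let $f(k,b)$ be the value of $F$ for $h_x=k$ and $a_y=b$. By~\eqref{eq:slope}, \eqref{eq:per}, and Lemmas~\ref{lem:cone} and~\ref{lem:circle}(ii), we may apply Lemma~\ref{lem:Stokes} with $Z_k=\omega\circ\Phi_x(\cdot\,,0)$, and $A(Z_k)\ge0$ for every $k$. Let $\E'$ denote the average over the phases at sites other than $x,y$. Using~\eqref{eq:HF} and keeping only the annulus $4\pi^2<|k|<40$, we find
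\begin{align*}
-\E[\sigma_x\sigma_y\,|\,\rho]\,&=\,\frac2{(2\pi)^2}\,\E'\bigg[\int_{|k|<\rho_x}A(Z_k)\,dk\bigg]\\
&\ge\,\frac1\pi\int_{4\pi^2}^{40}\E'\bigg[\frac1{2\pi}\int_\T A(Z_{r\omega(a_x)})\,da_x\bigg]\,r\,dr.
\end{align*}
For each $r$ in this range, we apply Lemmas~\ref{lem:three} and~\ref{lem:swept} with the amplitude at $x$ replaced by $r$. They show that the last expectation is at least $\frac1{16}\sin^3(\frac\pi{66})|\det M(x,y)|$. Thus $-\E[\sigma_x\sigma_y\,|\,\rho]\gtrsim|\det M(x,y)|$ on a set of amplitudes of probability $p^4$. For all other amplitudes this quantity is nonnegative by Lemma~\ref{lem:sign}, and~\eqref{eq:Jdet} follows.

Now let $x,y\in\Lambda_{L/2}$ and $w:=x-y$ with $|w|\ge C$. By Lemma~\ref{lem:G} and Taylor's formula,
\[M(x,y)\,=\,\frac1{2\pi|w|^2}\Big(\operatorname{Id}-2\,\frac{w\otimes w}{|w|^2}\Big)+O\big(|w|^{-3}+L^{-2}\big).\]
The matrix in parentheses is a reflection, with determinant $-1$. Hence $|\det M(x,y)|\gtrsim|w|^{-4}$ for $C_0\le|w|\le L/C_0$ if $C_0$ is large enough, which proves~\eqref{eq:J4}.
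\end{proof}

\subsection{Super-roughness}\label{sec:rough}
All terms in~\eqref{eq:Dirichlet} are nonnegative. We may therefore keep only pairs of sites to which~\eqref{eq:J4} applies, and it remains to sum over scales.

\begin{proof}[Proof of Theorem~\ref{th:rough}]
We treat point values first and smooth averages second.

\step1 Proof of~\eqref{eq:one} and~\eqref{eq:two}.\\
For~\eqref{eq:one}, set $x:=0$, $f:=\delta_0$, and $R:=L$. For~\eqref{eq:two}, set $f:=\delta_x-\delta_y$ and $R:=|x-y|\le L$. In both cases let $v:=Gf$. The square $x+\Lambda_{R/8}$ is contained in $\Lambda_{L/2}$. By Lemma~\ref{lem:G}, for $\xi\in\Lambda_{R/8}\setminus\{0\}$,
\[v_{x+\xi}\,=\,-\tfrac1{2\pi}\log|\xi|+\tilde v_\xi+O(|\xi|^{-2}),\]
where $\tilde v$ has Lipschitz constant $O(R^{-1})$.

Let $K\ge\max\{C_0,16\}$ be a large universal constant, and consider $\xi,w\in\Z^2$ with
\begin{equation}\label{eq:range}
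K^2\le|\xi|\le R/K,\qquad K\le|w|\le|\xi|,\qquad w\cdot\xi\ge\tfrac12|w||\xi|.
\end{equation}
Both $\xi$ and $\xi+w$ then belong to $\Lambda_{R/8}$. Moreover $|\xi+w|\ge|\xi|+\frac12|w|$, so that $\log|\xi+w|-\log|\xi|\ge|w|/(4|\xi|)$. For $K$ large enough, we deduce
\[|v_{x+\xi+w}-v_{x+\xi}|\,\ge\,\frac{|w|}{8\pi|\xi|}-C\frac{|w|}R-\frac C{|\xi|^2}\,\gtrsim\,\frac{|w|}{|\xi|}.\]
By~\eqref{eq:J4} we also have $J(x+\xi,x+\xi+w)\gtrsim p^4|w|^{-4}$. For each $\xi$ in~\eqref{eq:range}, the sum of $|w|^{-2}$ over the allowed $w$ is $\gtrsim\log(|\xi|/K)\ge\frac12\log|\xi|$. Theorem~\ref{th:force}(i) now yields, for $R\ge K^6$,
\[\E\bigg[\Big(\sum_{z\in\Lambda}f_z\varphi_z\Big)^2\bigg]\,\gtrsim\,p^4\sum_{K^2\le|\xi|\le R/K}\frac{\log|\xi|}{|\xi|^2}\,\gtrsim\,p^4\log^2R.\]

\step2 Proof of~\eqref{eq:smooth}.\\
Take $f:=-\Delta\chi^L$, so that $Gf=\chi^L$. By Taylor's formula and convergence of Riemann sums, as $L\uparrow\infty$,
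\[\sum_{z\in\Z^2}(\chi^L_{z+w}-\chi^L_z)^2\,=\,\int_{\R^2}(w\cdot\nabla\chi)^2+o(|w|^2),\]
uniformly for $0<|w|\le\sqrt L$. For $L$ large, the nonzero terms in this sum have $z,z+w\in\Lambda_{L/2}$. We insert~\eqref{eq:J4} into~\eqref{eq:Dirichlet} and keep the pairs $(z,z+w)$ with $C_0\le|w|\le\sqrt L$. This set of vectors $w$ is invariant under rotation by a right angle, so
\[\E\bigg[\Big(\sum_{z\in\Lambda}\varphi_z\,\Delta\chi^L_z\Big)^2\bigg]\,\gtrsim\,p^4\Big(\frac12\int_{\R^2}|\nabla\chi|^2+o(1)\Big)\sum_{C_0\le|w|\le\sqrt L}|w|^{-2}.\]
The last sum is $(\pi+o(1))\log L$, which proves~\eqref{eq:smooth}.
\end{proof}

\end{document}
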